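# The section conjecture for superelliptic curves of large degree over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be any number field, and let $f\in K[x]$ be a separable polynomial of degree at least $2$ that does not take the value $1$ on $K$. We prove Grothendieck's **section conjecture** for the projective curve $y^n=f(x)$ for **all sufficiently divisible** $n$. If $K=\mathbb Q$ and $f$ is reducible and omits the values $\pm1$, we prove it for **almost all** $n$. The main step is a rigidity theorem for sections that are congruent to a ramification point at finitely many places. It rests on complex multiplication. No modularity theorem is used, and nothing is assumed about Mordell–Weil or Tate–Shafarevich groups.

**Contents**

§0. Introduction/Main results
§1. Sections whose local points lie in a finite set
§2. Rigidity of sections at Fermat points
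§3. A criterion for geometric sections
§4. Divisors of shifted primes
§5. Sections of superelliptic curves

## §0. Introduction/Main results

Let $Y$ be a smooth, projective, geometrically connected curve of genus at least $2$ over a number field $K$. Each $P\in Y(K)$ determines a conjugacy class of sections $s_P$ of $\pi_1(Y)\twoheadrightarrow G_K$. Such sections are called **geometric**. Distinct points give distinct classes.

**Question (Grothendieck).** *Is every section of $\pi_1(Y)\twoheadrightarrow G_K$ geometric?*

When the answer is yes, we say that the **section conjecture holds** for $Y$.

Saïdi [Saïdi] studied the $p$-adic version of this question, in particular for sections coming from affinoids and formal germs. His Questions A and B are answered by the following theorem of a recent preprint.

**Local theorem** ([OpenAI], Theorem 1.1). *For a smooth, projective, geometrically connected curve of genus at least $2$ over a finite extension of $\mathbb Q_p$, every section comes from a unique rational point.*

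A section $s$ over $K$ is therefore **locally geometric**: at every finite place $v$ it comes from a point $P_v=P_v(s)\in Y(K_v)$. It remains to show that these local points come from one global point.

Few cases of this global problem are in the literature. Some curves have no sections at all ([Stix1], [Harari–Szamuely]). For curves with rational points, the known method needs a map to an abelian variety of rank $0$ whose Tate–Shafarevich group has no nonzero divisible subgroup ([Stoll], [Stix2], [OpenAI]). It covers $X_0(N)$ and $X_1(N)$ over $\mathbb Q$. Zhou [Zhou] used Serre's modularity theorem to reduce the Fermat curves over $\mathbb Q$ to the case of $X_0(N)$. For general $Y$, Betts and Stix [Betts–Stix] proved that each $P_v$ lies in a finite set when $K$ contains no CM field.

We consider $f\in K(x)$ satisfying the following condition.

**(H)** *The function $f$ has at least three distinct zeros and poles in $\mathbb P^1(\bar K)$, and their multiplicities have greatest common divisor $1$.*

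Every separable polynomial of degree at least $2$ satisfies (H). Let $X_n$ be the smooth projective model of $y^n=f(x)$. It is geometrically connected.

**Theorem A.** *Let $K$ be **any number field**. Suppose that $f$ satisfies (H) and does not take the value $1$ on $\mathbb P^1(K)$. Then there is $N\ge1$ such that, for **every multiple** $n$ of $N$, the curve $X_n$ has genus at least $2$ and **the section conjecture holds** for it. All its rational points lie above zeros or poles of $f$.*

If $f$ is a monic polynomial, or has a simple zero in $K$, then $X_n(K)\neq\emptyset$. So the theorem is not in general a statement about empty sets. There is no condition on the Galois group of $f$.

**Theorem B.** *Let $K$ be $\mathbb Q$ or an imaginary quadratic field. Suppose that $f$ satisfies (H), that its divisor involves at least three closed points, and that no value of $f$ on $\mathbb P^1(K)$ is a root of unity. Then the conclusions of Theorem A hold for all $n$ in a set of **natural density one**.*

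For example, fix $r\ge2$. The section conjecture holds over $\mathbb Q$ for the Erdős–Selfridge curve
$$y^n=x(x+1)\cdots(x+r-1)$$
for almost all $n$. Indeed, a rational solution of $f(x)=\pm1$ would be an integer, and $f$ takes even values on integers.

Both theorems come from a rigidity statement. Call $Q\in Y(K)$ a **Fermat point** if there are a prime $\ell\ge5$, a finite extension $K'/K$, and a nonconstant $t\in K'(Y)$ such that:

- $t(Q)=0$;
- all ramification indices of $t$ above $0,1,\infty$ are divisible by $\ell$;
- some element of $G_{K'}$ acts on $\mu_\ell$ by inversion.

The last condition holds whenever $\ell$ is unramified in $K'$.

**Theorem C (Rigidity).** *Let $Q\in Y(K)$ be a Fermat point. There is a **finite** set $T$ of places of good reduction such that every section $s$ with $P_v(s)\equiv Q \pmod v$ for all $v\in T$ is conjugate to $s_Q$.*

We also obtain a consequence for arbitrary curves.

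**Corollary D.** *Every curve $Y$ as above has a cyclic cover $Y'\to Y$ for which the section conjecture holds and $Y'(K)\to Y(K)$ is bijective.*

To prove Theorem C we construct an abelian scheme over $Y$ whose fibre at $Q$ is a product of two CM abelian varieties. Finitely many congruences force the Galois representations attached to $s$ to have the same semisimplification as those of this fibre. A duality argument shows that they split, with denominators bounded independently of the prime. Serre–Tate theory then makes $P_v$ a CM point of bounded conductor for a density one set of $v$. There are only finitely many such points, and this forces $s$ to be geometric.

Several ingredients have precedents.

- §1 adapts arguments of [Stoll], [Stix2] and [Tamagawa].
- Faltings' finiteness lemma was applied to sections in [Betts–Stix].
- Representations attached to sections through the Legendre family appear in [Stix2], [Steklov] and [Zhou]. Steklov also uses endomorphisms of reductions to control where the local points meet $j=0$.
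- Hypergeometric abelian varieties were applied to Fermat-type curves in [Darmon] and [Alpöge].
- The auxiliary primes of §§4–5 are in the tradition of Sophie Germain and [Adleman–Heath-Brown].

We do not prove the section conjecture in general. We give no explicit value of $N$. We also do not treat the case where $f$ takes the value $1$, which produces a rational point on every $X_n$ to which Theorem C need not apply.

All arguments below concern locally geometric sections. The local theorem is used only to know that every section is of this kind.

### Notations

- A **curve** is smooth, projective and geometrically connected. A **place** is a finite place, and $\mathbb F_v$ is its residue field. The place has **degree one** if $\mathbb F_v$ is a prime field.
- From now on a **section** is a locally geometric section of a curve of genus at least $2$, taken up to conjugation by the geometric fundamental group. Its local points are compatible with morphisms of curves and with finite extensions of $K$.
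- A **Chebotarev set** of $K$ consists of all but finitely many of the places with a given Frobenius class in a given finite Galois extension. It has positive density.

## §1. Sections whose local points lie in a finite set

Let $Y/K$ have genus at least $2$ and Jacobian $J$. Let $\mathrm{Sel}_m\subset H^1(K,J[m])$ be the finite group of classes that come from $J(K_v)/m$ at every place $v$. Put
$$\mathfrak S=\mathfrak S(J/K)=\varprojlim_m \mathrm{Sel}_m\subset H^1(K,TJ).$$
This is a profinite group containing $J(K)$. Since $J(K_v)$ is profinite, there are homomorphisms $\mathrm{loc}_v:\mathfrak S\to J(K_v)$. At good places they induce $\mathrm{red}_v:\mathfrak S\to J(\mathbb F_v)$.

For a section $s$ and a point $z\in Y(K)$, the abelianised difference of $s$ and $s_z$ is a class $\kappa(s,z)\in\mathfrak S$. It satisfies
$$\mathrm{loc}_v\,\kappa(s,z)=[P_v-z],\qquad \kappa(s,z')=\kappa(s,z)+[z-z'].$$

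**Lemma 1.1.** *Let $\kappa_1,\dots,\kappa_r\in\mathfrak S$ be nonzero. There are $m\geq 1$ and a Chebotarev set $\Sigma$ with the following property. If $\kappa'\in\mathfrak S$ has the same image in $\mathrm{Sel}_m$ as some $\kappa_i$, then $\mathrm{red}_v\kappa'\neq0$ for all $v\in\Sigma$.*

*Proof.* We first find $m$ and one good place $v\nmid m$ such that
$$\mathrm{loc}_v\kappa_i\notin mJ(K_v)\quad\text{for all } i. \tag{1.1}$$

By Serre's theorem on homotheties, a single integer $m_0$ kills all the groups $H^1(K(J[m])/K,J[m])$ (cf. [Stoll], §3). Choose $m_1$ so that every nontorsion $\kappa_i$ has order greater than $m_0r$ in $\mathrm{Sel}_{m_1}$. Its restriction to $G_{K(J[m_1])}$ is then a homomorphism whose kernel has index greater than $r$. These kernels cannot cover the group. By Chebotarev's theorem, infinitely many $v$ satisfy $\mathrm{loc}_v\kappa_i\notin m_1J(K_v)$ for all nontorsion $\kappa_i$.

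The torsion $\kappa_i$ are nonzero torsion points of $J(K)$. Choose such a $v$, of good reduction, whose residue characteristic $p$ divides neither their orders nor $m_1$. Let $m$ be $m_1$ times the prime-to-$p$ part of $\#J(\mathbb F_v)$. Then $J(K_v)/m$ is the prime-to-$p$ part of $J(\mathbb F_v)$, and (1.1) holds.

Let $c_i$ be cocycles representing $\kappa_i$ modulo $m$. At a good place prime to $m$, condition (1.1) says that $c_i(\mathrm{Fr})\notin(\mathrm{Fr}-1)J[m]$ for all $i$. This depends only on the Frobenius class in the finite Galois extension cut out by $J[m]$ and the $c_i$, which is unramified at such places. So (1.1) holds on a Chebotarev set. At these places the kernel of reduction is $m$-divisible, and the lemma follows. ∎

**Proposition 1.2** (Stoll, Stix). *Let $s$ be a section of $Y/K$, let $K'/K$ be finite, and let $Z\subset Y_{K'}$ be a finite subscheme. If $P_w\in Z(K'_w)$ for a set of places $w$ of $K'$ of density one, then $s=s_z$ for some $z\in Y(K)$ lying in $Z$.*

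*Proof.* Enlarge $K'$ so that it is Galois over $K$ and all points of $Z$ are rational over it. By Lemma 1.1 over $K'$, one of the classes $\kappa(s,z)$ with $z\in Z(K')$ vanishes. Then $P_w=z$ for every $w$. Hence $z$ is fixed by every decomposition group in $\mathrm{Gal}(K'/K)$, so $z\in Y(K)$.

Let $Y'\to Y$ be the étale cover defined by an open subgroup containing $s(G_K)$. Then $s$ is a locally geometric section of $Y'$, with local points above $z$. The same argument gives a point of $Y'(K)$ above $z$. The inverse limit of these nonempty finite sets is nonempty. Thus $s(G_K)$ fixes a point above $z$ in the universal cover, and $s=s_z$. ∎

Applying this to a fibre gives the following.

**Corollary 1.3.** *Let $X\to Y$ be a nonconstant morphism of curves of genus at least $2$. A section of $X$ whose image is $s_z$ comes from a rational point above $z$.*

## §2. Rigidity of sections at Fermat points

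We prove Theorem C. By Proposition 1.2 it suffices to work over the field $K'$ in the definition of a Fermat point. So we assume that $t\in K(Y)$ and that some $\tau\in G_K$ inverts $\mu_\ell$.

Put $E=\mathbb Q(\zeta_\ell)$, $\mathcal O=\mathbb Z[\zeta_\ell]$ and $K_1=K(\mu_\ell)$.

### 2.1. An abelian scheme

For $\theta\ne0,1$, let $C_\theta$ be the curve
$$\eta^\ell=\xi(\xi-1)(\xi-\theta)^{\ell-3}.$$
It is totally ramified above $\xi=0,1,\theta,\infty$ and has genus $\ell-1$. The action of $\mu_\ell$ on $\eta$ gives an action of $\mathcal O$ on its Jacobian, defined once $\mu_\ell$ is adjoined.

By the Chevalley–Weil formula, the nontrivial characters of $\mu_\ell$ occur in the Lie algebra of the Jacobian with multiplicities
$$3\{j/\ell\}+\{-3j/\ell\}-1=\lfloor 3j/\ell\rfloor,\qquad 1\le j\le \ell-1. \tag{2.1}$$
At least one of these equals $1$.

**Lemma 2.1.1.** *The Jacobian of $C_t/K(Y)$ extends to a principally polarised abelian scheme $\mathcal A\to Y$ with an action of $\mu_\ell$. There is an equivariant decomposition $\mathcal A_Q=B_1\times B_2$ over $K$ into Jacobians of dimension $(\ell-1)/2$. Over $K_1$ both factors have complex multiplication by $\mathcal O$, and their CM types are different.*

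*Proof.* Good reduction needs to be checked only at closed points where $t=0$, $1$ or $\infty$. Work over the completion of $K(Y)$ at such a point. Using $\xi\mapsto1-\xi$ or $\xi\mapsto1/\xi$ if necessary, and rescaling $\eta$, we may write the curve as
$$\eta^\ell=c\,\xi(\xi-1)(\xi-\theta)^{\ell-3}.$$
Here $c$ is a unit, and $\theta\in\{t,1-t,1/t\}$ has positive valuation divisible by $\ell$.

The Gauss valuations in $\xi$ and in $\xi/\theta$ extend without ramification to the function field of the curve. Their residue curves have the form
$$\eta^\ell=c_1\,\xi^{\ell-2}(\xi-1),\qquad \eta^\ell=c_2\,\xi(\xi-1)^{\ell-3},$$
with $c_1,c_2$ nonzero in the residue field. Both are geometrically integral of genus $(\ell-1)/2>0$, so both are components of the stable reduction.

Their genera add up to $\ell-1$. Hence the Jacobian of the stable reduction is the product of their Jacobians. The local Galois group acts on the two components through its action on constants. In particular, inertia acts trivially on the Tate module. By the Néron–Ogg–Shafarevich criterion the Jacobian has good reduction, and the reduction is this product.

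If the two CM types at $Q$ were equal, all multiplicities in (2.1) would be even. ∎

### 2.2. The representations attached to a section

Fix a prime $q_0$. Choose a finite set $S$ of rational primes, containing $\ell$ and $q_0$, outside which $Y$, $\mathcal A$, $B_1$ and $B_2$ have smooth proper models. In the rest of this section, $w$ denotes a place of $K_1$ not above $S$.

The Frobenius endomorphism of $B_i$ modulo $w$ is multiplication by an element $\alpha_i(w)\in\mathcal O$. We have
$$\alpha_1(w)\neq\alpha_2(w)\quad\text{if $w$ has degree one.} \tag{2.2}$$
Indeed, the residue characteristic $p$ then splits completely in $E$. The element $\alpha_i(w)$ kills the Lie algebra of the reduction and satisfies $\alpha_i(w)\overline{\alpha_i(w)}=p$. So its prime divisors are exactly the $(\ell-1)/2$ primes through which $\mathcal O$ acts on that Lie algebra. These two sets of primes differ because the CM types differ.

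Let $s$ be a section and $q$ a prime. Through $s$, the group $G_K$ acts on the $q$-adic Tate module $T_q$ of a geometric fibre of $\mathcal A$. Put $V_q=T_q\otimes\mathbb Q$. The subgroup $G_{K_1}$ acts $\mathcal O$-linearly. On a decomposition group at $w$ there is an $\mathcal O$-linear isomorphism
$$T_q\simeq T_q(\mathcal A_{P_w}). \tag{2.3}$$
Since $Y$ is proper, $\mathcal A_{P_w}$ has good reduction. Thus $T_q$ is unramified outside $S\cup\{q\}$.

For an embedding $\psi:E\to\bar{\mathbb Q}_q$, let $V_\psi$ be the $\psi$-eigenspace of $V_q\otimes\bar{\mathbb Q}_q$. It is a two-dimensional representation of $G_{K_1}$. Let $\chi_{i,\psi}$ be the character obtained in the same way from $B_i$, so that $\chi_{i,\psi}(\mathrm{Fr}_w)=\psi(\alpha_i(w))$ for $w\nmid q$. By (2.2), $\chi_{1,\psi}\neq\chi_{2,\psi}$.

We use Faltings' lemma ([Faltings], proof of Satz 5). Fix a number field, a finite set of its places, a dimension, and a finite extension of $\mathbb Q_{q_0}$ as coefficient field. The lemma says that the character of a continuous Galois representation of this type, unramified outside the given set, is determined by its Frobenius traces at a fixed finite set of other places.

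**Lemma 2.2.1.** *There is a finite set $T$ of places of $K$, not above $S$, with the following property. If $P_v(s)\equiv Q\pmod v$ for all $v\in T$, then*
$$V_\psi\simeq\chi_{1,\psi}\oplus\chi_{2,\psi}\quad\text{for every $q$ and every $\psi$.}$$

*Proof.* Apply Faltings' lemma over $K_1$ to $V_\psi$, for one embedding $\psi$ into $\bar{\mathbb Q}_{q_0}$. Let $T$ be the set of places of $K$ below the resulting finite set.

At places above $T$, the abelian varieties $\mathcal A_{P_w}$ and $\mathcal A_Q$ have the same reduction. So this $V_\psi$ has character $\chi_{1,\psi}+\chi_{2,\psi}$. It follows that, for every $w$, the $E$-linear characteristic polynomial of Frobenius on the reduction of $\mathcal A_{P_w}$ is
$$(X-\alpha_1(w))(X-\alpha_2(w)).$$
This polynomial has coefficients in $E$ and does not depend on the Tate module used to compute it. By (2.3) and Chebotarev's theorem, every $V_\psi$, for every $q$, has constituents $\chi_{1,\psi}$ and $\chi_{2,\psi}$.

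It remains to prove that $V_\psi$ splits. The Weil pairing puts $V_\psi$ and $V_{\bar\psi}$ in perfect duality with values in $\bar{\mathbb Q}_q(1)$. Since $\tau$ inverts $\mu_\ell$, it maps $V_\psi$ onto $V_{\bar\psi}$. The same two statements hold for each $B_i$, because $B_i$ is defined over $K$. Hence, for $g\in G_{K_1}$,
$$\chi_{i,\psi}\,\chi_{i,\bar\psi}=\chi_{\mathrm{cyc}},\qquad \chi_{i,\psi}(\tau^{-1}g\tau)=\chi_{i,\bar\psi}(g).$$

Let $\Lambda\subset V_\psi$ be a stable line, with character $\chi_{i,\psi}$. Then $\tau\Lambda\subset V_{\bar\psi}$ is stable, with character $\chi_{i,\bar\psi}$. Its annihilator $\Lambda'\subset V_\psi$ is a stable line. The quotient
$$V_\psi/\Lambda'\simeq(\tau\Lambda)^\vee(1)$$
has character $\chi_{i,\psi}$. So $\Lambda'$ carries the other character, and $V_\psi=\Lambda\oplus\Lambda'$. ∎

### 2.3. Complex multiplication at the local points

Fix two places $w_1,w_2$ of degree one with different residue characteristics. Choose an integer $\Delta\ge1$ divisible in $\mathcal O$ by $\alpha_1(w_j)-\alpha_2(w_j)$ for $j=1,2$. Put
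$$R=\mathcal O\cdot(1,1)+\mathcal O\cdot(\Delta,0)\subset E\times E.$$
This order does not depend on $s$.

**Proposition 2.3.1.** *Let $s$ satisfy the congruences of Lemma 2.2.1. For every $w$ of degree one, $R$ embeds in $\mathrm{End}(\mathcal A_{P_w})$.*

*Proof.* Let $e_q$ be the equivariant projector onto $\bigoplus_\psi\chi_{1,\psi}$. For any $w\nmid q$ of degree one,
$$e_q=\frac{\mathrm{Fr}_w-\alpha_2(w)}{\alpha_1(w)-\alpha_2(w)}. \tag{2.4}$$
So $e_q$ is an endomorphism of $V_q$. Its image and kernel have rank one over $E\otimes\mathbb Q_q$. They are isomorphic, as Galois modules with $E$-action, to $V_q(B_1)$ and $V_q(B_2)$. Taking $w=w_1$ or $w_2$ in (2.4) gives
$$\Delta e_q\,T_q\subset T_q\quad\text{for every prime } q. \tag{2.5}$$

Now fix $w\mid p$ of degree one. Let $A$ be the abelian scheme over the valuation ring of $K_{1,w}$ that extends $\mathcal A_{P_w}$. Let $A_0$ be its special fibre, with Frobenius endomorphism $\pi$. Define
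$$e=\frac{\pi-\alpha_2(w)}{\alpha_1(w)-\alpha_2(w)}\in\mathrm{End}(A_0)\otimes\mathbb Q .$$
For $q\ne p$, the element $e$ acts on $V_q(A_0)$ as $e_q$. It is therefore an idempotent other than $0$ and $1$, and $\Delta e$ is integral at $q$.

At $p$ we use Tate's theorem that the Tate module functor on $p$-divisible groups over this valuation ring is fully faithful ([Tate], Theorem 4). It has two consequences.

- By (2.3) and (2.5), $\Delta e_p$ is an endomorphism of $A[p^\infty]$.
- There is an $\mathcal O$-linear isogeny between $A[p^\infty]$ and $B_1[p^\infty]\times B_2[p^\infty]$ under which $e_p$ becomes the first projection.

On special fibres, this isogeny carries $\pi$ to $(\alpha_1(w),\alpha_2(w))$. So $e$ also becomes the first projection. In other words, $\Delta e_p$ reduces to $\Delta e$ on $A_0[p^\infty]$.

Thus $\Delta e$ is integral at every prime, so it is an endomorphism of $A_0$. Its action on $A_0[p^\infty]$ lifts to $A[p^\infty]$. By the Serre–Tate theorem ([Katz], Theorem 1.2.1) and Grothendieck's existence theorem, it lifts to an endomorphism of $A$. Together with $\mathcal O$, this endomorphism generates a copy of $R$. ∎

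*Proof of Theorem C.* Let $\Theta$ be the set of $\theta\in\mathbb C\setminus\{0,1\}$ such that $R$ embeds in the endomorphism ring of $\mathrm{Jac}(C_\theta)$. This set is finite, for the following reasons.

- There are finitely many complex abelian varieties of dimension $\ell-1$ with a faithful action of $R$. Their first homology is an $R$-lattice in $E\times E$. Such lattices fall into finitely many classes, and each has finitely many compatible complex structures.
- An abelian variety has finitely many principal polarisations up to isomorphism ([Narasimhan–Nori]). By Torelli's theorem, only finitely many curves occur.
- Each such curve has finitely many automorphisms, so it is isomorphic to $C_\theta$ for only finitely many $\theta$.

The set $\Theta$ is stable under $\mathrm{Aut}(\mathbb C)$, so it is a finite subscheme of $\mathbb P^1_{\mathbb Q}$.

Put $Z=t^{-1}(\Theta\cup\{0,1,\infty\})$. Let $s$ satisfy the congruences of Lemma 2.2.1. By Proposition 2.3.1, $P_w\in Z$ for all $w$ of degree one. These places have density one, so Proposition 1.2 gives $s=s_z$ with $z\in Z(K)$.

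The set $Z$ does not depend on $s$. Add to $T$ one good place at which the points of $Z(K)$ are pairwise incongruent. Then $z=Q$. ∎

## §3. A criterion for geometric sections

In our applications, the local points are congruent to points of a finite set, but possibly to different points at different places. The next result handles this.

**Theorem 3.1.** *Let $Y/K$ have genus at least $2$. Let $Z\subset Y$ be a nonempty finite subscheme all of whose $K$-rational points are Fermat points. Let $M/K$ be a finite Galois extension over which all points of $Z$ are rational.*

*Then there are finitely many Chebotarev sets $\Sigma_1,\dots,\Sigma_r$ of $M$ with the following property. Suppose that $s$ is a section of $Y/K$, and that each $\Sigma_j$ contains a place $w$ at which $P_w(s)$ is congruent to a point of $Z(M)$. Then $s=s_z$ for some $z\in Z(K)$.*

*Proof.* For each $z\in Z(M)$ we choose a finite set $T_z$ of good places of $M$.

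- If $z\in Z(K)$, take the places above the set $T$ of Theorem C.
- Otherwise, choose $g\in\mathrm{Gal}(M/K)$ with $gz\ne z$. Take a single place $w$, above a good place $v$, that has Frobenius $g$ and satisfies $gz\not\equiv z\pmod w$. The reduction of $z$ at $w$ is not defined over $\mathbb F_v$. So $P_w(s)\not\equiv z$ for every section $s$ over $K$.

Let $m_0$ be a multiple of $\#J(\mathbb F_w)$ for all $w\in\bigcup_zT_z$. If $\kappa(s,z)$ vanishes in $\mathrm{Sel}_{m_0}(J/M)$, then $P_w\equiv z$ for all $w\in T_z$. This forces $z\in Z(K)$ and $s=s_z$.

Fix $z_0\in Z(M)$. If $s$ does not come from $Z(K)$, then $\kappa(s,z_0)$ lies in the compact set
$$\mathfrak K=\{\kappa\in\mathfrak S(J/M):\ \kappa+[z_0-z]\neq0\text{ in }\mathrm{Sel}_{m_0}\text{ for all }z\in Z(M)\}.$$

For $\kappa\in\mathfrak K$, apply Lemma 1.1 to the classes $\kappa+[z_0-z]$. We obtain an open neighbourhood of $\kappa$ and a Chebotarev set such that
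$$\mathrm{red}_w(\kappa'+[z_0-z])\ne0$$
for all $\kappa'$ in the neighbourhood, all $w$ in the set, and all $z\in Z(M)$.

Finitely many of these neighbourhoods cover $\mathfrak K$. Let $\Sigma_1,\dots,\Sigma_r$ be the corresponding sets. If $\kappa(s,z_0)$ lies in the $j$-th neighbourhood, then $P_w(s)$ is congruent to no point of $Z(M)$ for any $w\in\Sigma_j$. ∎

**Remark 3.2.** After shrinking $\Sigma_j$, we may assume that it is defined by an element $\sigma_j\in\mathrm{Gal}(L/M)$, where $L$ is Galois over $\mathbb Q$. Let $\mathcal P_j$ be the set of sufficiently large primes whose Frobenius class in $\mathrm{Gal}(L/\mathbb Q)$ contains $\sigma_j$. This is a Chebotarev set of $\mathbb Q$. Every $p\in\mathcal P_j$ lies below a place of degree one in $\Sigma_j$.

## §4. Divisors of shifted primes

This section is used only for Theorem B. For a prime $p$ and $n\in\hat{\mathbb Z}$, put
$$k_p(n)=\frac{p-1}{\gcd(n,p-1)}.$$
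It is the number of $n$-th powers in $\mathbb F_p^\times$.

**Proposition 4.1.** *Let $\mathcal P$ be obtained from a Chebotarev set of $\mathbb Q$ by removing a set with $O(X^{1/2})$ elements up to $X$. Let $\delta>0$. Then the positive integers $n$ such that $k_p(n)\le p^\delta$ for some $p\in\mathcal P$ have natural density one.*

*Proof.* Let the Chebotarev set be defined by a class $C$ in $G=\mathrm{Gal}(L/\mathbb Q)$. Write $\pi_C(y;k)$ for the number of primes $p\le y$ with Frobenius class $C$ and $p\equiv1\pmod k$. The Bombieri–Vinogradov theorem of [Murty–Murty] gives $\vartheta>0$ such that
$$\sum_{\substack{k\le X^\vartheta\\ (k,\,\mathrm{disc}\,L)=1}}\ \max_{y\le X}\Big|\pi_C(y;k)-\frac{|C|}{|G|}\frac{\pi(y)}{\varphi(k)}\Big|\ll\frac X{(\log X)^2}. \tag{4.1}$$

Fix $0<\beta<\min(\vartheta,\delta,1/2)$. For large $x$, put $H=x^\beta$. For $x<d\le2x$, put
$$r(d)=\#\{k\le H: kd+1\in\mathcal P\}.$$
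Sum first over $k$, keeping only those prime to $\mathrm{disc}\,L$, and apply (4.1) with $X=2Hx+1$. The removed primes contribute $O(HX^{1/2})$. We get
$$\sum_{x<d\le2x}r(d)\gg \frac{Hx}{\log x}.$$
On the other hand, the Brun–Titchmarsh inequality gives
$$r(d)\ll\frac{H}{\log x}\cdot\frac d{\varphi(d)}.$$
Since $\sum_{d\le2x}(d/\varphi(d))^2\ll x$, the Cauchy–Schwarz inequality shows that $r(d)>0$ for $\gg x$ values of $d\in(x,2x]$.

Let $\mathcal D_x$ be the set of $d\in(x,x^2]$ such that $kd+1\in\mathcal P$ for some $k\le d^\beta$. Summing over dyadic intervals gives
$$\sum_{d\in\mathcal D_x}\frac1d\gg\log x .$$

Give $\hat{\mathbb Z}$ its Haar probability measure. For $d\in\mathcal D_x$, consider the event that $v_q(n)=v_q(d)$ for all primes $q\le x^2$. These events are disjoint. By Mertens' theorem, each has measure
$$\frac1d\prod_{q\le x^2}\Big(1-\frac1q\Big)\gg\frac1{d\log x}.$$
So there is $c>0$ such that, for all large $x$, the set of $n$ with a divisor in $\mathcal D_x$ has measure at least $c$. For such $n$, some $p\in\mathcal P$ with $p>x$ satisfies $k_p(n)\le p^\beta$. Consequently
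$$\Omega=\Big\{n:\ \liminf_{p\in\mathcal P}\ k_p(n)/p^\beta<\infty\Big\}$$
has measure at least $c$.

The valuations $v_q(n)$ are independent and almost surely finite. Changing finitely many of them changes $k_p(n)$ by a factor bounded independently of $p$. By Kolmogorov's zero–one law, $\Omega$ has measure one.

Since $\beta<\delta$, the sets $\{n:k_p(n)\le p^\delta\}$, for $p\in\mathcal P$, cover $\Omega$. Finite unions of them therefore have measure arbitrarily close to one. Each finite union is periodic, so its measure is the natural density of the positive integers it contains. ∎

## §5. Sections of superelliptic curves

Let $f$ satisfy (H). Let $D\subset\mathbb P^1_K$ be the support of its divisor, and put $U=\mathbb P^1\setminus D$.

Call a prime $\ell\ge5$ **suitable** if it is unramified in the splitting field $K'$ of $D$ and divides none of the multiplicities of $f$. All but finitely many primes are suitable.

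**Lemma 5.1.** *If $\ell$ is suitable, then $X_\ell$ has genus at least $2$, and each of its rational points above $D$ is a Fermat point.*

*Proof.* The cover $X_\ell\to\mathbb P^1$ is totally ramified above $D$. So its genus is at least $(\ell-1)/2\geq 2$. Given a rational point above $D$, take for $t$ a coordinate on $\mathbb P^1_{K'}$ that sends its image to $0$ and two other points of $D$ to $1$ and $\infty$. ∎

For $\ell\mid n$ there is a morphism $X_n\to X_\ell$ over $\mathbb P^1$. We use one observation in both proofs below. Let $Z\subset X_\ell$ be the full inverse image of a finite subscheme $Z_0\subset\mathbb P^1$. At all but finitely many places, a point of $X_\ell$ is congruent to a point of $Z$ whenever its image is congruent to a point of $Z_0$. This holds because the cover extends to a finite flat morphism of smooth models.

*Proof of Theorem A.* Fix a suitable $\ell$. Let $Z\subset X_\ell$ be the inverse image of $Z_0=f^{-1}\{0,1,\infty\}$. Since $f$ omits the value $1$, all points of $Z(K)$ lie above $D$. By Lemma 5.1 they are Fermat points.

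Theorem 3.1 and Remark 3.2 give sets $\mathcal P_1,\dots,\mathcal P_r$. Choose a large prime $p_j\in\mathcal P_j$ for each $j$, and put
$$N=\ell\prod_{j=1}^r(p_j-1).$$

Let $N\mid n$, and let $s$ be a section of $X_n$. Let $w\in\Sigma_j$ be a place of degree one above $p_j$. Write $a_w$ for the image of $P_w(s)$ in $\mathbb P^1$. Either $a_w$ is congruent to a point of $D$, or $f(a_w)$ is a unit and an $n$-th power. In the second case $f(a_w)\equiv1\pmod w$, because $p_j-1$ divides $n$. In both cases $a_w$ is congruent to a point of $Z_0$.

By Theorem 3.1, the image of $s$ on $X_\ell$ comes from $Z(K)$. By Corollary 1.3, $s$ comes from a rational point of $X_n$ above $D$. ∎

We now assume the hypotheses of Theorem B. The group $\mathcal O(U)^\times/K^\times$ has rank at least $2$. Choose $u\in\mathcal O(U)^\times$ multiplicatively independent of $f$ modulo constants. Replacing $u$ by a power, we arrange that $\mathrm{ord}_Pf$ divides $\mathrm{ord}_Pu$ for each closed point $P\in D$. Let $h$ be the class number of $K$.

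**Lemma 5.2.** *There is a finite set $\Gamma\subset K^\times$, independent of $n$, with the following property. For every section $s$ of $X_n$ there is $\gamma\in\Gamma$ such that*
$$u(P_v)^h\in\gamma K_v^{\times n}$$
*at every place $v$ for which $P_v$ lies above $U$.*

*Proof.* The divisor of $u$ on $X_n$ is divisible by $n$. So $u^{1/n}$ defines an étale $\mu_n$-torsor over $X_n$. Pulling it back by $s$ gives a class in $K^\times/K^{\times n}$, represented by some $c\in K^\times$.

The fibre of this torsor is locally constant on $X_n(K_v)$. Hence the image of $c$ in $K_v^\times/K_v^{\times n}$ is $u(P'_v)$, for any point $P'_v$ above $U$ sufficiently close to $P_v$. We may take $P_v'=P_v$ when $P_v$ lies above $U$.

For $P\in D$, the function
$$u_P=u\,f^{-\mathrm{ord}_Pu/\mathrm{ord}_Pf}$$
is invertible on $U\cup\{P\}$. These open sets cover $\mathbb P^1$. By compactness, $\min_P|v(u_P(a))|$ is bounded for $a\in U(K_v)$. It is zero for all but finitely many $v$, because the cover and the functions $u_P$ extend over a ring of $S$-integers.

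Since $f(P'_v)$ is an $n$-th power, $v(c)\equiv v(u_P(P'_v))\pmod n$ for every $P\in D$. Therefore $(c)=\mathfrak b\,\mathfrak a^n$, where $\mathfrak b$ lies in a finite set of fractional ideals independent of $n$ and $s$.

Thus $c^h$ is an $n$-th power times a generator of $\mathfrak b^h$. There are only finitely many such generators, because $K$ has finitely many units. ∎

For $\gamma\in\Gamma$, put $g_\gamma=u^h/\gamma$. The image of $(f,g_\gamma):U\to\mathbb G_m^2$ lies in no translate of a proper algebraic subgroup. By the theorem of Ihara, Serre and Tate ([Lang]), it contains only finitely many torsion points. Hence
$$W=\{a\in U(\bar K):\ f(a)\text{ and }g_\gamma(a)\text{ are roots of unity for some }\gamma\in\Gamma\}$$
is a finite subscheme over $K$. By hypothesis it has no $K$-rational point.

**Lemma 5.3.** *There is a set $\mathcal B$ of primes, with $O(X^{1/2})$ elements up to $X$, with the following property. Let $p\notin\mathcal B$, let $v\mid p$, and let $k\le p^{1/10}$. If $\bar a\in U(\mathbb F_v)$ satisfies*
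$$f(\bar a)^k=g_\gamma(\bar a)^k=1$$
*for some $\gamma\in\Gamma$, then $\bar a$ lies on the reduction of $W$.*

*Proof.* Put into $\mathcal B$ the finitely many primes at which $U$, $f$ or some $g_\gamma$ has bad reduction. For the other primes, extend $v$ to $\bar K$. Then $\bar a$ is the reduction of a point $a$ with $f(a)^k=1$, and also of a point $b$ with $g_\gamma(b)^k=1$. If $a=b$, this point lies in $W$.

For fixed $k$ there are $O(k^2)$ such pairs with $a\ne b$. Their heights are bounded independently of $k$, and each pair is defined over a field of degree $O(k^2)$. By the product formula, a pair is congruent at places above only $O(k^2)$ rational primes. So a set $\mathcal B_k$ of $O(k^4)$ primes contains all exceptions for this $k$.

Add to $\mathcal B$ every $p$ that lies in $\mathcal B_k$ for some $k\le p^{1/10}$. The number of these primes up to $X$ is
$$\ll\sum_{k\le X^{1/10}}k^4\ll X^{1/2}.\qquad ∎$$

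*Proof of Theorem B.* Fix a suitable $\ell$. Let $Z\subset X_\ell$ be the inverse image of $D\cup W$. Its rational points lie above $D$, so they are Fermat points. Theorem 3.1 and Remark 3.2 give sets $\mathcal P_1,\dots,\mathcal P_r$, from which we discard finitely many primes of bad reduction.

By Proposition 4.1, every $n$ outside a set of density zero has the following property: for each $j$ there is $p_j\in\mathcal P_j\setminus\mathcal B$ with $k_{p_j}(n)\le p_j^{1/10}$.

Take such an $n$ divisible by $\ell$, and a section $s$ of $X_n$. Let $\gamma$ be given by Lemma 5.2. Let $w\in\Sigma_j$ be a place of degree one above $p_j$, and let $\bar a\in\mathbb P^1(\mathbb F_{p_j})$ be the reduction of the image of $P_w(s)$.

Suppose that $\bar a$ is not on the reduction of $D$. Then $f(\bar a)$ and $g_\gamma(\bar a)$ are nonzero $n$-th powers in $\mathbb F_{p_j}$, so both have order dividing $k_{p_j}(n)$. By Lemma 5.3, $\bar a$ lies on the reduction of $W$.

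Thus Theorem 3.1 applies to the image of $s$ on $X_\ell$. By Corollary 1.3, $s$ comes from a rational point above $D$.

We have shown that, for each suitable $\ell$, the conclusion fails only for a set of multiples of $\ell$ of density zero. The integers with no suitable prime factor below $B$ have density $\prod(1-1/\ell)$, where the product runs over suitable $\ell<B$. This tends to $0$ as $B\to\infty$, which proves the theorem. ∎

*Proof of Corollary D.* The set $Y(K)$ is finite by [Faltings]. Choose a nonconstant $x\in K(Y)$ that is regular and unramified at every point of $Y(K)$. Choose a separable polynomial $f_0$ of degree at least $2$ that vanishes on $x(Y(K))$ and has a root above which $x$ is unramified.

By Hilbert's irreducibility theorem, there is $c\in K^\times$ such that $f=cf_0$ does not take the value $1$ on $K$. Let $N$ be given by Theorem A, and let $Y'\to Y$ be the cover defined by $y^N=f(x)$.

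The function $f(x)$ has a simple zero on $Y_{\bar K}$, so $Y'$ is geometrically connected. The cover is totally ramified above $Y(K)$, so $Y'(K)\to Y(K)$ is bijective. Finally, $Y'$ maps onto $X_N$, and Corollary 1.3 shows that all its sections are geometric. ∎

## References

[Adleman–Heath-Brown] Adleman, L. M., Heath-Brown, D. R., The first case of Fermat's last theorem, Invent. Math. 79 (1985), 409–416.

[Alpöge] Alpöge, L., Modularity and effective Mordell I, arXiv:2109.07917.

[Betts–Stix] Betts, L. A., Stix, J., Galois sections and $p$-adic period mappings, Ann. of Math. 201 (2025).

[Darmon] Darmon, H., Rigid local systems, Hilbert modular forms, and Fermat's last theorem, Duke Math. J. 102 (2000), 413–449.

[Faltings] Faltings, G., Endlichkeitssätze für abelsche Varietäten über Zahlkörpern, Invent. Math. 73 (1983), 349–366.

[Harari–Szamuely] Harari, D., Szamuely, T., Galois sections for abelianized fundamental groups, Math. Ann. 344 (2009), 779–800.

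[Katz] Katz, N., Serre–Tate local moduli, in Surfaces algébriques, Lecture Notes in Math. 868, Springer, 1981, 138–202.

[Lang] Lang, S., Division points on curves, Ann. Mat. Pura Appl. 70 (1965), 229–234.

[Murty–Murty] Murty, M. R., Murty, V. K., A variant of the Bombieri–Vinogradov theorem, in Number Theory (Montreal, 1985), CMS Conf. Proc. 7, 1987, 243–272.

[Narasimhan–Nori] Narasimhan, M. S., Nori, M. V., Polarisations on an abelian variety, Proc. Indian Acad. Sci. Math. Sci. 90 (1981), 125–128.

[OpenAI] OpenAI, The $p$-adic section conjecture, preprint, 2026, github.com/openai/math.

[Saïdi] Saïdi, M., Local sections of arithmetic fundamental groups of $p$-adic curves, arXiv:2310.19556.

[Steklov] Steklov, B., A $\mathrm{GL}_2$-characterization of the birational section conjecture over $\mathbb Q$, arXiv:2612.15698.

[Stix1] Stix, J., On the period-index problem in light of the section conjecture, Amer. J. Math. 132 (2010), 157–180.

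[Stix2] Stix, J., On the birational section conjecture with local conditions, Invent. Math. 199 (2015), 239–265.

[Stoll] Stoll, M., Finite descent obstructions and rational points on curves, Algebra Number Theory 1 (2007), 349–391; errata, 2017.

[Tamagawa] Tamagawa, A., The Grothendieck conjecture for affine curves, Compositio Math. 109 (1997), 135–194.

[Tate] Tate, J., $p$-divisible groups, in Proceedings of a Conference on Local Fields (Driebergen, 1966), Springer, 1967, 158–183.

[Zhou] Zhou, Z.-P., The section conjecture for projective Fermat curves over the rational numbers, arXiv:2612.37200.
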